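\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\Q}{\mathbf Q}
\newcommand{\Z}{\mathbf Z}
\newcommand{\C}{\mathbf C}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\per}{\mathrm{per}}
\newcommand{\Exp}{\mathrm{Exp}}
\newcommand{\spec}{\mathrm{sp}}
\newcommand{\bH}{\mathbf H}
\newcommand{\bX}{\mathbf X}
\newcommand{\bz}{\mathbf z}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cW}{\mathcal W}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\co}{\mathcal O}
\newcommand{\gn}{\mathfrak n}
\newcommand{\gp}{\mathfrak p}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[subsection]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
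\newtheorem{Def}[Thm]{Definition}
\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}
\renewcommand{\labelenumi}{(\alph{enumi})}

\begin{document}

\title{Bounded quadratic twists}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Bounds for the Selmer group of a modular form begin with a nonzero central
value or derivative, and this is usually supplied by a quadratic twist.
We show that finitely many twists suffice for all forms of a given tame
level. For every integer $N$ and prime $p$ there is a finite set of
quadratic characters such that each newform of even weight and level
dividing some $Np^n$ has a twist in the set with nonzero central value.
In weight two, with trivial character, it also has a twist in the set with
a simple zero. Thus the least nonvanishing quadratic twist is bounded
independently of the weight and of $n$. The proof rests on the Noetherian
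property of the Iwasawa algebra of $\GL_2(\Z_p)$ and of the $p$-adic Hecke
algebra.
\end{abstract}

\maketitle

\section{Introduction}

Let $f$ be a newform of even weight $k$, and for a fundamental discriminant
$D$ let $\chi_D$ be the quadratic character of $\Q(\sqrt D)$. To study $f$
by means of CM points one must choose an imaginary quadratic field $K$.
In the formalism of Howard \cite{How}, which abstracts a construction of
Bertolini and Darmon \cite{BD}, this choice produces a special element.
It is a $p$-adic $L$-function or a Heegner class according to the sign of
the functional equation over $K$, and the bounds on Selmer groups require
it to be nonzero. Over the anticyclotomic $\Z_p$-extension this is supplied
by the theorems of Cornut and Vatsal \cite{Cor,Vat}. Over $K$ itself it
amounts, in weight two, to the nonvanishing of a central value or
derivative. This can fail, and the field must be chosen to suit the form.

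The passage from nonvanishing to arithmetic is now well understood in many
cases. Howard's criterion for equality in the main conjecture was verified
under mild hypotheses in \cite{BCK}, and the full Birch and Swinnerton-Dyer
formula in analytic rank at most one has been announced for elliptic curves
over $\Q$ in \cite{OAI}. Much less is known about the nonvanishing itself
when $f$ varies. That some twist $f\otimes\chi_D$ has nonzero central
value, or a simple zero when the sign demands it, is due to Waldspurger
\cite{Wal}, Bump, Friedberg and Hoffstein \cite{BFH}, Murty and Murty
\cite{MM}, and in general to Friedberg and Hoffstein \cite{FH}. Hoffstein
and Kontorovich \cite{HK} bounded the least $|D|$ with
$L(f\otimes\chi_D,k/2)\ne0$ by a power of the conductor of $f$, and
conjectured that an arbitrarily small power suffices.

We prove that in the weight aspect, and in the aspect of the power of one
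prime in the level, the least such $|D|$ is \emph{bounded}. Fix a prime $p$
and an integer $N$ prime to $p$. There is a finite set of discriminants
with the following two properties. Every newform of even weight, of any
character, and of level dividing some $Np^n$, has a twist from the set with
nonzero central value. Every such form of weight two and trivial character
also has a twist from the set with a simple zero. The precise statement is
Theorem \ref{main}. There is no hypothesis on $p$, on the residual
representation, or on the local representation at $p$.

It follows that a fixed finite list of imaginary quadratic fields supplies a
Heegner point of infinite order on every simple factor of every $J_0(Np^n)$.
It also follows that a Kohnen newform of given level has a nonzero Fourier
coefficient whose index is bounded independently of the weight. For values
we prove more than nonvanishing: among twists with prescribed local
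behavior, the least $p$-adic valuation is attained on a finite set which
does not depend on the form (Theorem \ref{finiteness}).

The argument is roughly as follows. For the members of one Hida family,
twisted central values are interpolated by elements of a Noetherian ring
(see for example \cite{Ste}), and such a statement is easily deduced. For
general $f$ the central value is the image of Kato's class under a dual
exponential map, and this map does not vary analytically with $f$. We
therefore apply the Noetherian property before taking the dual exponential.
If $p$ splits in $\Q(\sqrt D)$ then twisting by $\chi_D$ does not change the
Galois representation at $p$. The localizations of Kato's classes for all
such $D$ then lie in a single finitely generated module over
$\Z_p[[\GL_2(\Z_p)]]$, which is independent of $f$. Finitely many of the
twists generate all the others. If these have central value zero for some
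$f$, then so do all the others, contrary to \cite{FH}. For derivatives the
role of Kato's classes is played by $p$-adic logarithms of Heegner points,
which we regard as elements of the $p$-adic Hecke algebra.

Both interpolations are known. Kato's classes were placed in completed
cohomology by Colmez \cite{Col}, and were studied over deformation spaces by
Nakamura \cite{Nak} and by Colmez and Wang \cite{CW}. The description of
logarithms of Heegner points by $p$-adic modular functions is due to
Bertolini, Darmon and Prasanna \cite{BDP}, and at arbitrary level to Liu,
Zhang and Zhang \cite{LZZ}. We derive the forms that we need, so as to avoid
residual hypotheses. The new step is the comparison of different twists
inside one Noetherian module.

One expects more than we prove. In the self-dual case, all but finitely
many of our forms should vanish at the center to the least order permitted
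by their sign, with no twist at all. We do not prove this. Our finite set
is not effective, and we obtain nothing about derivatives in weight greater
than two. It would be interesting to treat the triple product periods
discussed in the introduction to \cite{How} in the same way. For them even
the analogue of the theorem of \cite{FH} seems to be unknown.

\section{Zeta elements over the Iwasawa algebra of $\GL_2(\Z_p)$}
\label{S:zeta}

In this section we compare the critical values of different quadratic
twists. The conventions are those of Kato \cite{Kato}. Throughout the
article we fix embeddings $\Qbar\hookrightarrow\C$ and
$\Qbar\hookrightarrow\Qbar_p$, and a positive integer $N$ prime to $p$.
Let $\cF$ be the set of normalized cuspidal newforms, of any weight $k\ge2$
and any character, whose level divides $Np^n$ for some $n$. We write $f^*$
for the complex conjugate of $f$, and $L^{(M)}$ for an $L$-function without
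its Euler factors at the primes dividing $M$.

\subsection{Modular curves}

For $M\ge3$ let $Y(M)$ be the curve over $\Q$ classifying elliptic curves
with a basis $(e_1,e_2)$ of their $M$-torsion. Let $\mathcal H$ be the first
relative cohomology of the universal elliptic curve, and for $k\ge2$ put
$$
V_k(M)=H^1(Y(M)(\C),\Sym^{k-2}\mathcal H).
$$
Comparison with \'etale cohomology gives an action of $G_\Q$ on
$V_k(M)\otimes\Z_p$. The involution of $V_k(M)$ induced by complex
conjugation is denoted $\iota$. We extend it linearly and put
$x^\pm=\frac12(1\pm\iota)x$. Let $\cM_k(M)$ be the $\Q$-vector space of
modular forms of weight $k$ on $Y(M)$. There is an injective period map
and, for $1\le r\le k-1$, a dual exponential map
\begin{align*}
\per&:\cM_k(M)\otimes\C\to V_k(M)\otimes\C,\\
\exp^*&:H^1(\Q_p,V_k(M)\otimes\Q_p(k-r))\to\cM_k(M)\otimes\Q_p.
\end{align*}
An element $\alpha\in\GL_2(\Z/M)$ acts by pullback $\alpha^*$, compatibly
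with all these structures. Let $A_c$ and $B_d$ be the pullbacks by
$\mathrm{diag}(c,1)$ and $\mathrm{diag}(1,d)$.

For $1\le j\le k-1$ let $\delta_M(k,j)\in V_k(M)$ be Poincar\'e dual to the
path from $0$ to $i\infty$, with coefficient $e_1^{j-1}e_2^{k-j-1}$, under
the uniformization $\tau\mapsto(\C/(\Z\tau+\Z),\tau/M,1/M)$. By a theorem
of Ash and Stevens \cite[Theorem 13.6]{Kato},
\begin{equation}\label{ash stevens}
V_k(M)=\sum_{\alpha,j}\Z\cdot\alpha^*\delta_M(k,j).
\end{equation}

For a newform $g$ of weight $k$, let $V(g)$ be its two-dimensional Betti
realization and $S(g)$ its line of cusp forms, both over $\Qbar$. We say
that $g$ \emph{occurs} in level $M$ if the Galois representation
$V(g)\otimes\Qbar_p$ is a constituent of $V_k(M)\otimes\Qbar_p$. An
idempotent $x\mapsto x_g$ in the Hecke algebra then cuts out the isotypic
parts of $V_k(M)\otimes\Qbar$ and $\cM_k(M)\otimes\Qbar$. They have the form
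$$
V_k(M)_g=V(g)\otimes U_g,\qquad \cM_k(M)_g=S(g)\otimes U_g
$$
with the same multiplicity space $U_g$. In particular, for either sign
$\epsilon$, some complex multiple of $\per^\epsilon$ is an isomorphism of
$\Qbar$-vector spaces $\cM_k(M)_g\to V_k(M)_g^\epsilon$. The series
$$
Z_M(s)=\sum_{(m,M)=1}T'(m)A_m^{-1}m^{-s}
$$
of \cite[\S4.5]{Kato}, in which $T'(m)$ is the dual Hecke operator, acts on
$V_k(M)_g$ as $L^{(M)}(g^*,s)$.

\subsection{Completed cohomology}

Put $G=\GL_2(\Z_p)$ and $\Lambda=\Z_p[[G]]$. This ring is left and right
Noetherian by a theorem of Lazard \cite{Laz}. For $L$ prime to $p$ define
$$
\bH(L)=\varprojlim_m H^1\big(Y(Lp^m)_{\Qbar},(\Z/p^m)(2)\big),
$$
the limit being taken over trace maps. It is a $\Lambda$-module with
commuting continuous actions of $G_\Q$ and $\GL_2(\Z/L)$. Set
$$
\bX=H^1(\Q_p,\bH(N)).
$$

\begin{Lem}\label{noetherian}
The $\Lambda$-module $\bX$ is Noetherian.
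\end{Lem}

\begin{proof}
Let $G'$ be the kernel of $G\to\GL_2(\Z/p^2)$. By Shapiro's lemma,
$\bH(N)$ is the first cohomology of $Y(Np^2)(\C)$ with coefficients in a
local system which is free of rank one over $\Z_p[[G']]$. This space has
the homotopy type of a finite graph, so $\bH(N)$ is finitely generated over
$\Lambda$. The group $G_{\Q_p}$ is topologically finitely generated, and a
continuous cocycle is determined by its values on generators. Hence $\bX$
is a subquotient of a finite direct sum of copies of $\bH(N)$.
\end{proof}

Fix $n\ge2$, $k\ge2$, $r\in\Z$ and $1\le j\le k-1$. On $Y(Lp^m)$ the level
structure gives a basis $e_1,e_2$ of the Tate module modulo $p^m$, whose
Weil pairing is a generator $\zeta$ of $\mu_{p^m}$. Take the cup product
with $e_1^{j-1}e_2^{k-j-1}\otimes\zeta^{\otimes(-r)}$, take the trace to
$Y(Lp^n)$, and let $m\to\infty$. This defines the continuous
$G_\Q$-equivariant \emph{moment map}
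$$
\mu_{r,j}:\bH(L)\to V_k(Lp^n)\otimes\Z_p(k-r)
$$
of \cite[\S8.4]{Kato}. The monomials in $e_1,e_2$ span a representation of
$G$. Thus for $\alpha\in G$ there is a matrix
$(b_{ij})\in\GL_{k-1}(\Z_p)$ with
\begin{equation}\label{moments}
\mu_{r,j}\circ\alpha^*=\sum_i b_{ij}\,\alpha^*\circ\mu_{r,i}.
\end{equation}

\begin{Def}
Suppose $1\le r\le k-1$. For a $\Lambda$-submodule $\cZ\subset\bX$ put
$$
\Exp(\cZ)=\sum_{j=1}^{k-1}\exp^*\mu_{r,j}(\cZ)
\subset\cM_k(Np^n)\otimes\Q_p.
$$
\end{Def}

This depends on $n$, $k$ and $r$, and it carries sums of submodules to sums.

\begin{Lem}\label{generators}
If $\cZ$ is generated over $\Lambda$ by a set $\Sigma$, then $\Exp(\cZ)$ is
generated over $\Z_p$ by the elements $\alpha^*\exp^*\mu_{r,j}(x)$ with
$\alpha\in G$, $x\in\Sigma$ and $1\le j\le k-1$.
\end{Lem}

\begin{proof}
By (\ref{moments}) these elements span the sum of the images of the
$\Z_p[G]$-module generated by $\Sigma$. The maps $\exp^*\mu_{r,j}$ are
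continuous, and take values in a finitely generated $\Z_p$-module, all of
whose submodules are closed. The claim follows since $\Z_p[G]$ is dense in
$\Lambda$.
\end{proof}

\subsection{Zeta elements}

Let $c$ and $d$ be integers prime to $6Lp$. Kato's symbols of Siegel units
in $K_2(Y(Lp^m))$ are compatible under norms \cite[Proposition 2.3]{Kato},
and their Chern classes define an element
$$
{}_{c,d}z_L\in H^1(\Q,\bH(L)).
$$
Put $M=Lp^n$. The image of this element under $\mu_{r,j}$ is the class
denoted ${}_{c,d}z^{(p)}_{M,M}(k,r,j)$ in \cite[\S8.4]{Kato}. Abbreviate
\begin{align*}
y_M(r,j)&=\exp^*\mu_{r,j}({}_{c,d}z_L),\\
\gamma_M(r,j)&=(c^2-c^{r+1-j}A_c)(d^2-d^{r+j+1-k}B_d)\,\delta_M(k,j).
\end{align*}

Let $H^1_{\mathrm{Iw}}(g)$ be the Iwasawa cohomology of $V(g)$ over the rings
$\Z[\mu_{p^m},1/p]$, with scalars extended to $\Qbar_p$. Write
$b\mapsto\sigma_b$ for the inverse of the cyclotomic character. For
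$1\le r\le k-1$ and a character $\psi$ of $(\Z/p^m)^\times$, define
$$
\spec_{r,\psi}:H^1_{\mathrm{Iw}}(g)\to S(g)\otimes\Qbar_p
$$
by twisting $k-r$ times, projecting to $\Q(\mu_{p^m})$, and applying
$\exp^*$ followed by $\sum_b\psi(b)\sigma_b$. Then
\begin{equation}\label{semilinear}
\spec_{r,\psi}(\sigma_bx)=b^{r-k}\psi(b)^{-1}\spec_{r,\psi}(x).
\end{equation}

\begin{Thm}[Kato]\label{kato}
\
\begin{enumerate}
\item The element $y_M(k-1,j)$ lies in $\cM_k(M)$, and on cuspidal parts
$$
\per(y_M(k-1,j))^+=Z_M(k-1)\,\gamma_M(k-1,j)^+.
$$
\item The module $H^1_{\mathrm{Iw}}(g)$ is free of rank one over
$\Z_p[[\Z_p^\times]]\otimes\Qbar_p$.
\item There is a linear map $\bz:V(g)\to H^1_{\mathrm{Iw}}(g)$ such that
$\spec_{r,\psi}(\bz(\gamma))$ lies in $S(g)$ and, with
$\epsilon=(-1)^{k-r-1}\psi(-1)$,
$$
\per\big(\spec_{r,\psi}(\bz(\gamma))\big)^\epsilon
=(2\pi i)^{k-r-1}L^{(p)}(g^*,\psi,r)\,\gamma^\epsilon.
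$$
\end{enumerate}
\end{Thm}

\begin{proof}
Part (a) is \cite[Theorems 4.6 and 9.5]{Kato}. Parts (b) and (c) are
\cite[Theorems 12.4(2) and 12.5(1)]{Kato}.
\end{proof}

The action of $G$ mixes the moments, so we need (a) for every pair $(r,j)$.
The following is the analogue for $Y(M)$ of \cite[Lemma 13.10]{Kato}, and is
proved in the same way.

\begin{Prop}\label{reciprocity}
Suppose that $g$ occurs in level $M$ and that $1\le r,j\le k-1$. Then
$y_M(r,j)_g$ lies in $\cM_k(M)_g$ and, with $\epsilon=(-1)^{k-r-1}$,
$$
\per(y_M(r,j)_g)^\epsilon
=(2\pi i)^{k-r-1}L^{(M)}(g^*,r)\,\gamma_M(r,j)_g^\epsilon.
$$
\end{Prop}

\begin{proof}
The Weil pairing defines finite \'etale maps
\begin{equation}\label{cyclotomic trace}
Y(Mp^m)\to Y(M)\otimes\Q(\mu_{p^m}).
\end{equation}
Form $\mu_{k,j}({}_{c,d}z_L)$ in level $Mp^m$, take its trace along
(\ref{cyclotomic trace}), and project to the $g$-part. As $m$ varies these
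classes define $x\in H^1_{\mathrm{Iw}}(g)\otimes U_g$. Twisting $x$ a total
of $k-r$ times replaces $\mu_{k,j}$ by $\mu_{r,j}$ in this construction, and
so $\spec_{r,1}(x)=y_M(r,j)_g$.

Let $P_\ell(X)$ be the Euler polynomial of $g^*$ at $\ell$. The operators
$A_c$ and $B_d$ act on $U_g$, and we claim that
\begin{equation}\label{factorization}
x=(c^2-c^{k+1-j}\sigma_cA_c)(d^2-d^{j+1}\sigma_dB_d)
\prod_{\ell\mid L}P_\ell(\ell^{-k}\sigma_\ell^{-1})\cdot
(\bz\otimes1)(\delta_M(k,j)_g).
\end{equation}
Apply Theorem \ref{kato}(a) in level $Mp^m$ and take the trace along
(\ref{cyclotomic trace}). The trace converts $A_b$ and $B_b$ into
$A_b\otimes\sigma_b$ and $B_b\otimes\sigma_b$. It takes $\delta_{Mp^m}(k,j)$
to the copy of $\delta_M(k,j)$ indexed by the standard embedding of
$\Q(\mu_{p^m})$. We find that $\spec_{k-1,\psi}(x)$ is algebraic, and that
the part of sign $\psi(-1)$ of its period agrees with that of
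$$
L^{(M)}(g^*,\psi,k-1)\,
(c^2-c^{k-j}\psi(c)^{-1}A_c)(d^2-d^j\psi(d)^{-1}B_d)\,\delta_M(k,j)_g.
$$
By (\ref{semilinear}) and Theorem \ref{kato}(c), the same is true of the
right hand side of (\ref{factorization}). The two sides therefore have the
same image under every $\spec_{k-1,\psi}$.

By theorems of Jacquet--Shalika and Rohrlich \cite[Theorem 13.5]{Kato}, the
value $L^{(p)}(g^*,\psi,k-1)$ is nonzero for all but finitely many $\psi$.
For such $\psi$ the map $\spec_{k-1,\psi}$ is nonzero on a generator of
$H^1_{\mathrm{Iw}}(g)$. Theorem \ref{kato}(b) and the Weierstrass
preparation theorem show that these maps have no common kernel, which proves
(\ref{factorization}). Now apply $\spec_{r,1}$ to both sides.
\end{proof}

\subsection{Twisted traces}
\label{traces}

\begin{Def}
A fundamental discriminant $D\ne1$ is \emph{$p$-split} if it is prime to
$Np$ and $\chi_D(p)=1$. Its \emph{type} is the collection of signs
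$\chi_D(-1)$ and $\chi_D(\ell)$ for the primes $\ell\mid N$.
\end{Def}

Fix a $p$-split $D$ and take $L=N|D|$. Let $w$ be the primitive $|D|$-th
root of unity on $Y(Lp^n)$ given by the Weil pairing. The Gauss sum
$\sum_a\chi_D(a)w^a$ has square $D$. Dividing it by $\sqrt D$ we obtain a
locally constant function $s_D$ with values $\pm1$, defined over
$\Q(\sqrt D)$. We choose the square root so that $s_D=1$ on the component
which carries $\delta_{Lp^n}(k,j)$. Let $t_D$ be multiplication by $s_D$,
followed by the trace along $Y(Lp^n)\to Y(Np^n)$.

The operator $t_D$ is defined on $V_k$, on $\cM_k\otimes\Q(\sqrt D)$ and on
$\bH$, and commutes with $\per$ and with the moment maps. Since
$\sqrt D\in\Q_p$, it also commutes with $G_{\Q_p}$ and with $\exp^*$.

\begin{Lem}\label{trace properties}
The operator $t_D$ has the following properties.
\begin{enumerate}
\item $t_D\alpha^*=\chi_D(\det\alpha)\,\alpha^*t_D$ for
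$\alpha\in\GL_2(\Z/Lp^n)$.
\item $t_D\iota=\chi_D(-1)\,\iota t_D$.
\item $t_D\delta_{Lp^n}(k,j)=\delta_{Np^n}(k,j)$.
\item If $f$ occurs in level $Np^n$ then $g=f\otimes\chi_D$ occurs in level
$Lp^n$, and $(t_Dx)_f=t_D(x_g)$.
\end{enumerate}
\end{Lem}

\begin{proof}
Pullback by $\alpha$ raises $w$ to the power $\det\alpha$, and complex
conjugation inverts it. This gives (a) and (b). Under Poincar\'e duality the
trace is the direct image of cycles, which gives (c). Finally,
$$
t_D:V_k(Lp^n)\otimes\Qbar_p\to V_k(Np^n)\otimes\Qbar_p(\chi_D)
$$
is surjective and $G_\Q$-equivariant, so it respects isotypic parts. This
proves (d) for $V_k$, and the case of $\cM_k$ follows by applying $\per$.
\end{proof}

\begin{Def}
Let $\cZ_D\subset\bX$ be the $\Lambda$-submodule generated by the images
under $t_D$ of the localizations at $p$ of the classes
$\alpha^*{}_{c,d}z_L$, for all $\alpha\in\GL_2(\Z/L)$ and all $c,d$ prime to
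$6Lp$.
\end{Def}

Note that $\cZ_D$ does not depend on $n$, $k$ or $r$.

\begin{Prop}\label{lattice}
Let $f\in\cF$ have weight $k$ and level dividing $Np^n$. Fix an integer $r$
with $k/2\le r\le k-1$, and fix a type. There are $\Omega\in\C^\times$ and
a nonzero finitely generated $\Z_p$-submodule
$\Delta\subset\cM_k(Np^n)_f\otimes\Qbar_p$ with the following property. For
every $p$-split $D$ of the given type, the number
$$
\cL(D)=L(f^*\otimes\chi_D,r)/\Omega
$$
is algebraic, and $\Exp(\cZ_D)_f=\cL(D)\cdot\Delta$.
\end{Prop}

\begin{proof}
Put $g=f\otimes\chi_D$ and $\epsilon=(-1)^{k-r-1}\chi_D(-1)$. The Euler
factors of $g^*$ at the primes dividing $D$ are trivial, and those at the
primes dividing $Np$ depend only on the type of $D$. Hence
$$
L^{(Lp)}(g^*,r)=e\cdot L(f^*\otimes\chi_D,r)
$$
with $e$ independent of $D$. The inverse roots of the Euler polynomial at
$\ell$ have absolute value at most $\ell^{(k-1)/2}<\ell^r$, so $e\ne0$.
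Choose $\Omega$ so that
$$
\pi=\big((2\pi i)^{k-r-1}e\,\Omega\big)^{-1}\per^\epsilon
$$
is an isomorphism $\cM_k(Np^n)_f\to V_k(Np^n)_f^\epsilon$ over $\Qbar$.

By Lemma \ref{generators}, the module $\Exp(\cZ_D)_f$ is spanned by the
elements $(t_D\alpha^*y_{Lp^n}(r,j))_f$, as $\alpha\in\GL_2(\Z/Lp^n)$, $j$,
$c$ and $d$ vary. By Proposition \ref{reciprocity} and Lemma
\ref{trace properties}, $\pi$ takes such an element to
$\pm\cL(D)\gamma_f^\epsilon$, where
$$
\gamma=\alpha^*\big(c^2-\chi_D(c)c^{r+1-j}A_c\big)
\big(d^2-\chi_D(d)d^{r+j+1-k}B_d\big)\,\delta_{Np^n}(k,j).
$$
Let $\Gamma\subset V_k(Np^n)\otimes\Z_p$ be the $\Z_p$-span of these elements
$\gamma$. It is a closed submodule. The character $\chi_D$ is nontrivial and
has conductor prime to $Np$, so the pairs $(c,\chi_D(c))$ are dense in
$$
(\Z_p\times\Z/N)^\times\times\{\pm1\}.
$$
Thus $\Gamma$ is also spanned by the same expressions with
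$c,d\in(\Z_p\times\Z/N)^\times$ and with arbitrary signs in place of
$\chi_D(c)$ and $\chi_D(d)$. In particular it does not depend on $D$.

Summing over the four choices of signs shows that $\Gamma$ contains
$4\alpha^*\delta_{Np^n}(k,j)$. By (\ref{ash stevens}) it follows that
$\Gamma_f^\epsilon\ne0$. Hence some $\gamma_f^\epsilon$ is nonzero, which
shows that $\cL(D)$ is algebraic. Take $\Delta=\pi^{-1}(\Gamma_f^\epsilon)$.
\end{proof}

\subsection{The finiteness theorem}

\begin{Thm}\label{finiteness}
Let $\cD$ be any set of $p$-split discriminants, all of the same type. There
is a finite subset $\cD_0\subset\cD$ with the following property. Suppose
that $f\in\cF$ has weight $k$, that $r$ is an integer with
$k/2\le r\le k-1$, and that $L(f\otimes\chi_D,r)\ne0$ for some $D\in\cD$.
Then there is a $D_0\in\cD_0$ such that $L(f\otimes\chi_{D_0},r)\ne0$, and
such that for every $D\in\cD$ the ratio
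$$
L(f\otimes\chi_D,r)\big/L(f\otimes\chi_{D_0},r)
$$
is algebraic and is integral in $\Qbar_p$.
\end{Thm}

\begin{proof}
By Lemma \ref{noetherian} there is a finite subset $\cD_0\subset\cD$ with
$$
\sum_{D\in\cD}\cZ_D=\sum_{D\in\cD_0}\cZ_D.
$$
Given $f$ and $r$, choose $n\ge2$ so that the level of $f$ divides $Np^n$.
Apply $\Exp$ and project to the $f^*$-part. Proposition \ref{lattice},
applied to $f^*$, gives
$$
\cL(D)\Delta\subset\sum_{D'\in\cD_0}\cL(D')\Delta
$$
for every $D\in\cD$, where $\cL(D)=L(f\otimes\chi_D,r)/\Omega$. Choose an
ultrametric norm on the $\Qbar_p$-vector space containing $\Delta$. Its
maximum on $\Delta$ is finite and nonzero, and therefore
$$
|\cL(D)|_p\le\max_{D'\in\cD_0}|\cL(D')|_p.
$$
Take for $D_0$ a discriminant at which the maximum on the right is attained.
\end{proof}

\section{Values and derivatives of quadratic twists}

Let $\cF_0\subset\cF$ be the subset of forms of weight two and trivial
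character. For $f\in\cF_0$ let $A_f$ be the associated abelian variety,
which is simple over $\Q$. We call a fundamental discriminant $D\ne1$
\emph{split} if every prime dividing $2Np$ splits in $\Q(\sqrt D)$.

\subsection{The main theorem}

\begin{Def}
A \emph{Heegner pair} is a pair $(D_1,D_2)$ of coprime split discriminants
with $D_1>0>D_2$.
\end{Def}

The following theorem is proved in \S\ref{main proof}.

\begin{Thm}\label{main}
\
\begin{enumerate}
\item There is a finite set of split discriminants, depending only on $N$
and $p$, such that for every $f\in\cF$ of even weight $k$ some $D$ in the
set satisfies
$$
L(f\otimes\chi_D,k/2)\ne0.
$$
\item There is a finite set of Heegner pairs, depending only on $N$ and $p$,
such that for every $f\in\cF_0$ some $(D_1,D_2)$ in the set satisfies
$$
\mathrm{ord}_{s=1}\ L(f\otimes\chi_{D_1},s)\,L(f\otimes\chi_{D_2},s)=1.
$$
The Heegner point on $A_f$ attached to this pair has infinite order.
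\end{enumerate}
\end{Thm}

\begin{Cor}\label{abelian varieties}
There is a finite set $\cD$ of discriminants such that the following hold
for every $n$.
\begin{enumerate}
\item Every simple factor $A$ of $J_1(Np^n)$ has a quadratic twist $A^D$,
with $D\in\cD$, for which $A^D(\Q)$ is finite.
\item Every simple factor $A$ of $J_0(Np^n)$ has twists by elements of $\cD$
of ranks $0$ and $\dim A$, both with finite Shafarevich--Tate group.
\end{enumerate}
In particular there is one multiquadratic field over which every simple
factor of every $J_0(Np^n)$ has a point of infinite order.
\end{Cor}

\begin{proof}
Combine Theorem \ref{main} with \cite[Corollary 14.3]{Kato} for (a), and with
the theorems of Gross--Zagier \cite{GZ} and Kolyvagin--Logachev \cite{KL} for
(b).
\end{proof}

The only fact about twists of an individual form that we use is the
following, which is \cite[Theorems A and B]{FH} for holomorphic forms.

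\begin{Thm}[Friedberg--Hoffstein]\label{FH}
Let $f$ be a newform of even weight $k$, and let $\Psi$ be the set of
quadratic characters with prescribed components at a finite set of places.
\begin{enumerate}
\item If $f\ne f^*$, or if $f=f^*$ and some twist of $f$ by $\Psi$ has root
number $1$, then $L(f\otimes\chi,k/2)\ne0$ for infinitely many $\chi\in\Psi$.
\item If $f=f^*$ and every twist of $f$ by $\Psi$ has root number $-1$, then
$L'(f\otimes\chi,k/2)\ne0$ for infinitely many $\chi\in\Psi$.
\end{enumerate}
\end{Thm}

A form $f=f^*$ of even weight has trivial character, since otherwise it
would have complex multiplication by a real quadratic field. If its level is
$N_f$ and its root number is $w(f)$, then for $D$ prime to $N_f$
\begin{equation}\label{root number}
w(f\otimes\chi_D)=\chi_D(-N_f)\,w(f).
\end{equation}

\subsection{Logarithms on the ordinary locus}

The set $\cF_0$ is a finite union of classes, on each of which the
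prime-to-$p$ part $N_0$ of the level and the coefficients
$a_\ell(f)\in\{0,\pm1\}$ for $\ell\mid N_0$ are constant. Fix such a class
$\cC$. It is stable under Galois conjugation. For $n\ge2$ let $\cC_n$ be the
finite set of its members of level dividing $N_0p^n$. If $f\in\cC_n$ then
$$
f^\flat=\sum_{p\nmid m}a_m(f)q^m
$$
is a cusp form on $\Gamma_0(N_0p^n)$ killed by $U_p$. Let $S_n$ be the module
of $\Qbar_p$-linear combinations of these forms whose $q$-expansions lie in
$\Z_p[[q]]$.

Let $\cW$ be the ordinary locus, including the cusps, in the rigid curve
$X_0(N_0)$ over $\Q_p$. The canonical subgroup of order $p^n$ defines a
section $s:\cW\to X_0(N_0p^n)$ which fixes the cusp $\infty$. For a cusp form
$F$ of weight two on $\Gamma_0(M)$, let $\log_F:J_0(M)(\Qbar_p)\to\Qbar_p$ be
the logarithm attached to the differential $F\,dq/q$.

\begin{Lem}\label{primitive}
Let $F=\sum b_mq^m\in S_n$. The series $\sum m^{-1}b_mq^m$ is the expansion
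of a rigid function $\Phi_F$ on $\cW$, defined over $\Q_p$ and bounded by
$1$. For every $x\in\cW(\Qbar_p)$ with good reduction,
$$
\Phi_F(x)=\log_F(s(x)-\infty).
$$
\end{Lem}

\begin{proof}
The pullback of $F$ by $s$ is an integral $p$-adic modular form of weight
two. The operator $\theta=q\,d/dq$ preserves integral $p$-adic modular forms
and raises the weight by two \cite{Katz}. Since $b_m=0$ for $p\mid m$, the
forms $\theta^{(p-1)p^t-1}F$ converge as $t\to\infty$ to a form of weight
zero with the stated expansion. This is $\Phi_F$.

Put $H(x)=\log_F(s(x)-\infty)-\Phi_F(x)$. On an open disc an abelian integral
is given by the formal antiderivative \cite[\S3]{KRZ}. The two terms of $H$
have the same differential, so $H$ is constant on each residue disc of $\cW$.

Suppose that $x$ corresponds to an elliptic curve $E$ with good ordinary
reduction. The correspondence $U_p$ sends $s(x)$ to $s(x_1)+\dots+s(x_p)$,
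where the $x_i$ are the quotients of $E$ by its noncanonical subgroups of
order $p$. It sends $\infty$ to $p\cdot\infty$. As $U_p$ kills both $F$ and
$\Phi_F$, we obtain $\sum_iH(x_i)=0$. All the noncanonical subgroups reduce
to the unique \'etale subgroup of order $p$ of the special fiber. Hence the
$x_i$ lie in one residue disc, and $H$ vanishes on that disc. Every residue
disc of good ordinary reduction arises in this way.
\end{proof}

\subsection{Heegner points in the Hecke algebra}

Let $R_n\subset\prod_{f\in\cC_n}\Qbar_p$ be the $\Z_p$-span of the elements
$(a_m(f))_f$ with $p\nmid m$. The Hecke relations show that it is a ring.
Put $R=\varprojlim R_n$, and write $t\mapsto t(f)$ for the homomorphism
$R\to\Qbar_p$ attached to $f\in\cC$.

\begin{Lem}\label{hecke}
The ring $R$ is Noetherian. The pairing
$$
\Big(t,\ \sum c_ff^\flat\Big)\mapsto\sum c_f\,t(f)
$$
is a perfect duality between the free $\Z_p$-modules $R_n$ and $S_n$.
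\end{Lem}

\begin{proof}
The first claim is standard. The Galois representations of the forms in $\cC$
define a continuous two-dimensional determinant with values in $R$, which is
unramified outside $N_0p$. Its traces generate $R$ topologically, because the
$a_\ell$ with $\ell\mid N_0$ are constant on $\cC$. Only finitely many
residual representations occur in a given tame level. Thus $R$ is a quotient
of a finite product of universal deformation rings of determinants, and these
are Noetherian \cite[\S3]{Che}.

Strong multiplicity one and the Galois stability of $\cC_n$ give
$R_n\otimes\Qbar_p=\prod_f\Qbar_p$. The functional $t\mapsto\sum c_ft(f)$
takes $R_n$ into $\Z_p$ exactly when $\sum c_ff^\flat$ has coefficients in
$\Z_p$. This proves the second claim.
\end{proof}

Let $(D_1,D_2)$ be a Heegner pair. Put $K=\Q(\sqrt{D_1D_2})$, and let $\chi$
be the nontrivial genus character attached to the pair. The discriminant of
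$K$ is odd, and every prime dividing $Np$ splits in $K$. Let $\gp$ be the
prime of $K$ determined by the embedding in $\Qbar_p$, so that
$\chi(\gp)=\chi_{D_1}(p)=1$. Choose an ideal $\gn$ with
$\co_K/\gn\cong\Z/N_0$. The elliptic curves $E$ with complex multiplication
by $\co_K$ form a torsor under the class group, and after choosing a base
point we regard $\chi$ as a function on them. For $n\ge0$ define
$$
P_n=\sum_E\chi(E)\,(E,E[\gn\gp^n])\in J_0(N_0p^n)(\Qbar).
$$
If $f\in\cC$ has level $N_0p^a$, the \emph{Heegner point} attached to the
pair is the image $P_f$ of $P_a$ in $A_f$.

\begin{Prop}\label{heegner element}
There is an element $\kappa_{D_1,D_2}\in R$ such that, for every $f\in\cC$,
the following are equivalent:
\begin{enumerate}
\item $\kappa_{D_1,D_2}(f)\ne0$,
\item $P_f$ has infinite order,
\item $L(f\otimes\chi_{D_1},s)L(f\otimes\chi_{D_2},s)$ has a simple zero at
$s=1$.
\end{enumerate}
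\end{Prop}

\begin{proof}
The points $x_E=(E,E[\gn])$ lie in $\cW$, and $E[\gp^n]$ is the canonical
subgroup of $E$. Lemma \ref{primitive} gives
$$
\log_F(P_n)=\sum_E\chi(E)\,\Phi_F(x_E)
$$
for $F\in S_n$. The group $G_{\Q_p}$ permutes the $x_E$ through powers of the
class of $\gp$. Since $\chi(\gp)=1$, the sum lies in $\Z_p$. These functionals
on the $S_n$ are compatible as $n$ varies. By Lemma \ref{hecke} they define an
element $\kappa_{D_1,D_2}\in R$ with
$$
\kappa_{D_1,D_2}(f)=\log_{f^\flat}(P_n)\qquad(f\in\cC_n).
$$

Let $f$ have level $N_0p^a$, and let $Q(X)=\sum_iu_iX^i$ be its Euler
polynomial at $p$, so that $f^\flat(z)=\sum_iu_if(p^iz)$. The degeneracy map
$z\mapsto p^iz$ pulls back $f\,dq/q$ to $p^if(p^iz)\,dq/q$. It replaces $E$ by
$E/E[\gp^i]$, and so takes $P_n$ to $P_a$. Therefore
$$
\kappa_{D_1,D_2}(f)=Q(p^{-1})\,\log_f(P_a),
$$
and $Q(p^{-1})\ne0$ by the Weil bound. The map $\log_f$ factors through
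$A_f$, so (a) implies (b).

For the converse we argue as in \cite{BSW}. The group $G_K$ acts on $P_a$
through $\chi$, and complex conjugation acts on it, up to sign, as the Fricke
involution. The subgroup generated by $P_f$ is therefore stable under $G_\Q$.
If it is infinite then it is Zariski dense, since $A_f$ is simple over $\Q$.
The $p$-adic analytic subgroup theorem \cite{FP} implies that an algebraic
point whose logarithm is killed by a nonzero invariant differential over
$\Qbar$ lies in a proper algebraic subgroup. Hence (b) implies (a).

Finally, the product in (c) is the Rankin $L$-function $L(f/K,\chi,s)$, which
has root number $-1$. By \cite[Theorem I.6.3]{GZ} its derivative at $1$ is a
nonzero multiple of the height of the $f$-component of $P_a$. This component
is nonzero exactly when $P_f$ has infinite order, because
$A_f(\Qbar)\otimes\Q$ is a vector space over the coefficient field of $f$.
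Thus (b) and (c) are equivalent.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
\label{main proof}

The positive split discriminants are $p$-split and have a single type, and the
same is true of the negative ones. Apply Theorem \ref{finiteness} to each of
these two sets, and take the union of the two finite subsets it provides. Let
$f\in\cF$ have even weight $k$. If $f=f^*$ then by (\ref{root number}) the
split discriminants of sign $w(f)$ give twists of root number $1$. In all
cases, therefore, Theorem \ref{FH}(a) provides a split $D$ with
$L(f\otimes\chi_D,k/2)\ne0$. By Theorem \ref{finiteness} with $r=k/2$, there
is such a $D$ in the finite set. This proves (a).

For (b) it suffices to treat one class $\cC$. By Lemma \ref{hecke}, the ideal
of $R$ generated by all the $\kappa_{D_1,D_2}$ is generated by those belonging
to a finite set of Heegner pairs. Let $f\in\cC$. By Theorem \ref{FH} and
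(\ref{root number}) there is a split $D_1>0$ such that
$L(f\otimes\chi_{D_1},s)$ has order at most one at $s=1$. In the same way
there is a split $D_2<0$ with this property, and we may require that the
primes dividing $D_1$ split in $\Q(\sqrt{D_2})$. Then $(D_1,D_2)$ is a Heegner
pair. The two twists have opposite root numbers, so the product of their
$L$-functions has a simple zero.

By Proposition \ref{heegner element}, the homomorphism $t\mapsto t(f)$ is
nonzero on the ideal. It is therefore nonzero on one of the finitely many
generators. A second application of Proposition \ref{heegner element}
completes the proof of Theorem \ref{main}.

\subsection{Forms of half-integral weight}

\begin{Cor}
Let $N$ be odd and squarefree. There is a constant $C(N)$ such that, for every
$\kappa\ge1$, every newform $\sum c(m)q^m$ in the Kohnen space of weight
$\kappa+1/2$ and level $4N$ has $c(|D|)\ne0$ for some fundamental discriminant
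$D$ with $|D|\le C(N)$.
\end{Cor}

\begin{proof}
Take $p=2$, and apply Theorem \ref{finiteness} to the set of all $p$-split
discriminants of each of the finitely many types. Let $C(N)$ bound the
resulting discriminants. Given a Kohnen newform, let $f$ be the corresponding
newform of weight $2\kappa$ and level $N$, with Atkin--Lehner eigenvalues
$w_\ell$. Consider the type defined by $\chi_D(-1)=(-1)^\kappa$ and
$\chi_D(\ell)=w_\ell$. For $D$ of this type, $|c(|D|)|^2$ is a nonzero
multiple of $L(f\otimes\chi_D,\kappa)$ by \cite[Corollary 1]{Koh}. Since
$w(f)=(-1)^\kappa\prod w_\ell$, these twists have root number $1$ by
(\ref{root number}). The claim follows from Theorems \ref{FH}(a) and
\ref{finiteness}.
\end{proof}

\end{document}
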